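\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newcommand{\eqdef}{\overset{\text{def}}{=}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{fact}{Fact}[section]

\title{Solving Eulerian Laplacian Systems without Logarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}{\footnotesize
We give a randomized algorithm that solves a linear system in the Laplacian of a directed Eulerian graph with $m$ arcs and polynomially bounded weights in expected time $O(m(\log\log m)^{O(1)}\log(1/\epsilon))$. The best previous bound known to us is $m\log^3n+n\log^6n$ for $n$ vertices, up to $\log\log n$ factors. The new bound matches the best published one for undirected graphs, apart from the exponent of $\log\log m$. It extends to nonsymmetric matrices that are diagonally dominant by rows and by columns. The algorithm thins out the graph by repeatedly projecting a random vector onto the solution space of a linear system, and computes each projection by ascent in the dual. The resulting graph has $n(\log\log n)^{O(1)}$ arcs and need not be a spectral approximation: it is accurate only in mean square, on each fixed vector. We show that one undirected solve turns this weak guarantee into a contraction of the expected error.}
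\end{abstract}

\section{Introduction}

Most fast solvers for graph Laplacians replace the input by a random sparse graph. If the replacement has to be accurate in all directions at once, matrix concentration inequalities charge logarithmic factors for it. An iterative method needs less, since at any moment it has only one error vector to reduce. For undirected graphs this observation has helped to remove every factor of $\log n$ from the running time. We do the same for directed Eulerian graphs.

\subsection{The problem}

Consider a connected directed graph with $m$ arcs and weights $w_e>0$. For an arc $e=(u\to v)$ write $\Delta_ey\eqdef y_v-y_u$. The Laplacian $L$ is defined by
\begin{equation}\label{eq:L}
x^\top Ly=\sum_{e=(u\to v)}w_e\,x_v\,\Delta_ey .
\end{equation}
We assume that the graph is {\em Eulerian}: at every vertex the incoming and outgoing weights have the same sum. Then $L\one=L^\top\one=0$, and $U\eqdef\frac12(L+L^\top)$ satisfies
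\[
\norm{y}_U^2\eqdef y^\top Uy=\tfrac12\En(y),\qquad \En(y)\eqdef\sum_e w_e(\Delta_ey)^2 .
\]
We call $\En$ the {\em energy}. An {\em $\epsilon$-solver} for $L$ is a randomized procedure which, for every $x$, on input $b=Lx$ returns $\hat x$ with
\begin{equation}\label{eq:solver}
\E\norm{\hat x-x}_U^2\le\epsilon^2\norm{x}_U^2 .
\end{equation}
Eulerian systems are the basic case of directed Laplacian systems. Computing stationary distributions, hitting times and PageRank vectors reduces to them \cite{CKPPSV}.

For undirected graphs, the work begun by Spielman and Teng \cite{ST} led to the bound $m(\log\log n)^{O(1)}\log(1/\epsilon)$ of Jambulapati and Sidford \cite{JS}. For Eulerian graphs, almost-linear time was reached in \cite{CKPPRSV} and nearly-linear time in \cite{CKKPPRS}. The fastest algorithm we know of combines the reduction of Peng and Song \cite{PS} with the sparsifier of Jambulapati, Sachdeva, Sidford, Tian and Zhao \cite{JSSTZ}. It takes time $m\log^3n+n\log^6n$, up to $\log\log n$ factors and the dependence on $\epsilon$. The question we settle is whether directions force any power of $\log n$ at all.

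\subsection{A solver built from projections}

Our solver is related to the stochastic dual ascent method of Gower and Richt\'arik \cite{GR}. They project a vector onto the solution space of a linear system by maximizing an unconstrained dual quadratic $D$, and recover a primal point $x(z)$ from a dual point $z$ by an affine map. The two are linked by
\begin{equation}\label{eq:GR}
D(z^*)-D(z)=\tfrac12\norm{x(z)-x(z^*)}^2 .
\end{equation}
Their convergence proof uses one expected matrix and asks nothing of an individual random sketch.

We too argue in expectation, and our projections have the same form as theirs. To change the weights of a graph while keeping it Eulerian, we project a random sign vector onto a slightly relaxed space of circulations. The dual of this projection is an {\em undirected} Laplacian system. A few coordinate ascent steps turn a rough dual solution into one that is accurate in every coordinate. Repeated reweighting gives a sparse Eulerian Laplacian $H$, which we analyze only through second moments.

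The symmetric part $U_H$ of $H$ may be far smaller than $U$ in some directions. A vector $z$ that nearly solves $Hz=b$ can therefore have a large error in the $U$-norm. We repair this with the filter
\begin{equation}\label{eq:filter}
\boxed{\quad \hat x=\arg\min_{x}\left\{\norm{x-z}_{U_H}^2+\delta^2\norm{x}_U^2\right\}=(U_H+\delta^2U)^\dagger U_Hz\quad}
\end{equation}
which is again an undirected system. Here $\delta$ is a small constant.

\subsection{The main results}

As in the papers above, we count exact arithmetic operations.

\begin{theorem}[\bf Running time]\label{thm:main}
Let $L$ be the Laplacian of a connected Eulerian graph with $m$ arcs and weights between $m^{-O(1)}$ and $m^{O(1)}$. For $0<\epsilon\le1/2$ there is an $\epsilon$-solver for $L$ whose expected running time, including all preprocessing, is
\[O\big(m(\log\log m)^{O(1)}\log(1/\epsilon)\big).\]
\end{theorem}

By Markov's inequality, replacing $\epsilon$ by $\epsilon\sqrt p$ gives relative error $\epsilon$ with probability $1-p$. The exponent of $\log\log m$ is a large absolute constant, and we make no claim about practical speed.

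From now on $N$ denotes the number of arcs of the original input, logarithms are to base two, and $q\eqdef\lceil\log\log N\rceil$. We assume that $N$ exceeds a suitable constant; smaller systems are solved directly. The main ingredient of Theorem~\ref{thm:main} is the following.

\begin{theorem}[\bf Sparsification in mean square]\label{thm:sparse}
There is an absolute constant $c_0$ with the following property. Let $\sqrt N\le n\le N$, and let $L$ be a connected Eulerian Laplacian with at most $n$ vertices, $m\le n\log N$ arcs and weights $N^{\pm O(1)}$. In expected time $(m+n)q^{O(1)}$ one can compute connected Eulerian Laplacians $L_1$ (deterministic) and $H$ (random) on the same vertices, with symmetric parts $U_1$ and $U_H$, such that $H$ has at most $nq^{c_0}$ arcs and, for all fixed $x,y$,
\begin{align}
|x^\top(L_1-L)y|&\le q^{-1}\norm x_U\norm y_U,\label{eq:L1}\\
\E\norm{(H-L_1)y}^2_{U_H^\dagger}+\E\norm{(H-L_1)^\top y}^2_{U_H^\dagger}&\le O(q^{-1})\norm y_{U_1}^2.\label{eq:H}
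\end{align}
\end{theorem}

The proofs relate to earlier work as follows.
\begin{itemize}
\item \textbf{Progress in expectation.} For undirected Laplacians this goes back to \cite{KOSZ,CKPPR}. Sparse graphs that preserve a fixed quadratic or bilinear form appear in \cite{CGPSSW,JSSTZ}. The filter \eqref{eq:filter} is what lets us use a guarantee of this kind inside a nonsymmetric recursion.
\item \textbf{Reweighting.} The closest earlier work is \cite{JSSTZ}. From it we take the idea of multiplicative reweighting along projected random signs, within clusters of small effective resistance. It has roots in discrepancy theory \cite{LM}. We need only $q^{O(1)}$ steps, each computed to accuracy $1/\log^{O(1)}N$.
\item \textbf{Restoring balance.} Patching degrees inside expanders comes from \cite{CKPPRSV}, and adding an undirected graph to absorb errors is used in \cite{KMP}. We patch through random hubs. We bound resistances by edge-disjoint forests, in the spirit of \cite{KX}. As in \cite{JS}, expensive routines run on graphs that have first been shrunk by a polylogarithmic factor.
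\item \textbf{Elimination.} Eliminating a strongly diagonally dominant block is from \cite{KLPSS,PS}. We do it through a cyclic cover of the block.
\end{itemize}

\subsection{Outline}

Section~\ref{sec:alg} states the algorithm and analyzes elimination and filtering. Section~\ref{sec:hubs} constructs the hubs. Section~\ref{sec:app} treats diagonally dominant matrices. Theorem~\ref{thm:sparse} is proved in Section~\ref{sec:proof1} and Theorem~\ref{thm:main} in Section~\ref{sec:proof2}. Section~\ref{sec:conc} lists what remains open. The appendix contains three elementary lemmas.

\section{The Algorithm}\label{sec:alg}

\subsection{Notation and cited results}

Parallel arcs are allowed. Loops do not affect \eqref{eq:L} and are dropped from directed graphs. We identify an undirected graph with its Laplacian $X$, which is the Eulerian Laplacian obtained by turning each edge into two opposite arcs of the same weight. We put $\norm r_{X^\dagger}\eqdef\sup\{x^\top r:\norm x_X\le1\}$. By Cauchy--Schwarz,
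\begin{equation}\label{eq:sub}
\Big\lVert\sum_ir_i\Big\rVert^2_{(\sum_iX_i)^\dagger}\le\sum_i\norm{r_i}^2_{X_i^\dagger}.
\end{equation}
The effective resistance $R_X(u,v)\eqdef\norm{\one_u-\one_v}^2_{X^\dagger}$ is the least value of $\sum_ef_e^2/w_e$ over unit flows $f$ from $u$ to $v$. We call this sum the cost of $f$.

We use three published results.

\begin{fact}[\cite{JS}]\label{f:JS}
A connected undirected graph with $\nu$ vertices, $\mu$ edges and polynomially bounded weights has an $\epsilon$-solver with expected time $O(\mu(\log\log\nu)^{O(1)}\log(1/\epsilon))$.
\end{fact}

\begin{fact}[\cite{CKKPPRS}]\label{f:base}
For a connected Eulerian graph with $\mu$ arcs and polynomially bounded weights, given $b=Lx$, one can find $\hat x$ with $\norm{\hat x-x}_U\le\epsilon\norm x_U$, with high probability, in time $\mu\log^{O(1)}(\mu/\epsilon)$.
\end{fact}

\begin{fact}[\cite{SW}]\label{f:SW}
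Given an unweighted graph with $\mu$ edges and $\phi\in(0,1)$, one can, with high probability and in time $O(\mu\phi^{-1}\log^4\mu)$, partition the vertices so that $O(\phi\mu\log^3\mu)$ edges are cut and each part has conductance at least $\phi$. Volumes are measured by the degrees in the whole graph.
\end{fact}

Before using Facts~\ref{f:JS} and~\ref{f:base} we add $\sqrt N$ pendant vertices, so that weights $N^{\pm O(1)}$ are polynomially bounded. Fact~\ref{f:JS} is needed only for $\epsilon\ge1/\log^{O(1)}N$, so scaling and rounding its weights to integers is harmless. The nonzero singular values of $L$ and $U$ are $N^{\pm O(1)}$. Hence we may run Fact~\ref{f:base} with $\epsilon=N^{-O(1)}$, test the Euclidean norm of the residual, and repeat on failure. This gives a $\frac12$-solver.

\subsection{The recursion}

Suppose we have a $\frac12$-solver. Applying it to the residual $k$ times, with fresh randomness, gives a $2^{-k}$-solver. So it suffices to reach accuracy $\frac12$, which is the task of Algorithm~\ref{alg:main}. Its input has at most $n$ vertices and $nq^{c_0}$ arcs, and the first call has $n=N$. The constants $K,\delta$ and the depth $J=O(q)$ are fixed in Section~\ref{sec:proof2}.

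\begin{algorithm}[!h]
\begin{algorithmic}[1]
\If{$n\le N/K^J$} \Return the output of the solver from Fact~\ref{f:base}\EndIf
\While{$L$ has more than $n/K$ vertices}
\State Replace $(L,b)$ by the smaller system of Proposition~\ref{p:elim}\Comment{Eliminate}
\EndWhile
\State Compute $L_1,H$ by Theorem~\ref{thm:sparse}, with $n/K$ in place of $n$\Comment{Sparsify}
\State $z=0$
\For{$k=1,\dots,\lceil2\log(1/\delta)\rceil$}
\State $z\gets z+\textsc{Solve}(H,\,b-Hz,\,n/K)$\Comment{Recurse}
\EndFor
\State Solve $(U_H+\delta^2U_1)\hat x=U_Hz$ to accuracy $\delta^2$ by Fact~\ref{f:JS}\Comment{Filter}
\State \Return $\hat x$, mapped back through the eliminations
\end{algorithmic}
\caption{$\textsc{Solve}(L,b,n)$}\label{alg:main}
\end{algorithm}

\subsection{Eliminating vertices}

\begin{proposition}\label{p:elim}
There is an absolute constant $C_1\ge1$ such that for every $\delta\in(0,1)$ the following holds for some $c=c(\delta)$. Let $L$ be a connected Eulerian Laplacian with $\nu\ge2$ vertices and $\mu$ arcs, and let $d=4\mu/\nu$. In expected time $O(\mu d^c)$ one can compute a connected Eulerian Laplacian $S$ with at most $\frac{63}{64}\nu$ vertices and $\mu d^c$ arcs. One call to an $\epsilon$-solver for $S$ and $O(\mu d^c)$ further operations give a $(C_1\epsilon+\delta)$-solver for $L$.
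\end{proposition}

\begin{proof}
{\em The block.} At least $\nu/2$ vertices meet at most $d$ arcs. Pick each of them with probability $1/8$. Let $F$ consist of the picked vertices that receive at most half of their in-weight from picked vertices and send at most half of their out-weight to picked vertices. Markov's inequality gives $\E|F|\ge\nu/32$, so $O(1)$ expected trials give $|F|\ge\nu/64$. Let $C$ be the complement of $F$.

{\em The cover.} Fix an integer $\ell\ge2$. Replace each $f\in F$ by copies $(f,j)$, $j\in\mathbb Z_\ell$. An arc $f\to f'$ inside $F$ becomes the $\ell$ arcs $(f,j)\to(f',j+1)$. An arc between $F$ and $C$ becomes one arc for each copy. All these arcs get $1/\ell$ of the old weight. The result $\hat L$ is Eulerian. Let $P$ copy values to the cover and let $\Pi$ average over copies. Then
\[\Pi P=I,\qquad\norm{Px}_{\hat U}=\norm x_U,\qquad\norm{\Pi z}_U\le\norm z_{\hat U},\]
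the last by convexity. The vector $\hat b=\hat LPx$ is obtained from $b=Lx$ by dividing each $b_f$ equally among the copies of $f$.

{\em Cutting the cover.} Reroute each arc $(f,\ell-1)\to(f',0)$ along the walks $(f,\ell-1)\to u\to v\to(f',0)$. Here $u$ ranges over the out-neighbours of $f$ in $C$ and $v$ over the in-neighbours of $f'$ in $C$, independently and in proportion to the weights of $f\to u$ and $v\to f'$. Call the result $L'$. The walks have three arcs, so $\hat U\preceq3U'$.

Apply Lemma~\ref{l:reroute} with the middle arcs as the special ones, and let $\mathcal R(z)$ be the weighted sum of $(\Delta z)^2+V(z)^2$ over the walks. By the choice of $F$, the weight rerouted through a first or last arc is at most that arc's own weight. Also, only one of the $\ell$ copies of any arc is involved. Hence
\[
\mathcal R(z)\le4\norm z_{\hat U}^2,\qquad\mathcal R(Px)\le\tfrac4\ell\norm x_U^2,\qquad|z^\top(L'-\hat L)y|\le3\sqrt{\mathcal R(z)\mathcal R(y)} .
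\]
In particular $U'\preceq13\hat U$. Let $L'x'=\hat b$ and $z=x'-Px$. Then $\norm z_{U'}^2=z^\top(\hat L-L')Px$, which gives
\begin{equation}\label{eq:cover}
\norm{x'-Px}_{U'}=O(\ell^{-1/2})\norm x_U,\qquad\norm{x'}_{U'}=O(\norm x_U).
\end{equation}

{\em Exact elimination.} In $L'$ the copies of $F$ span an acyclic graph, so they can be eliminated by substitution. The Schur complement $S$ on $C$ is a connected Eulerian Laplacian. It has one arc for each walk from $C$ to $C$ whose interior vertices are copies. The weight of this arc is the product of the weights on the walk, divided by the product of the weighted out-degrees of the interior vertices. There are $\mu d^{O(\ell)}$ such walks.

Since $L'$ is Eulerian, the walks through a given arc have total weight equal to the weight of that arc. They are generated by extending the arc forwards and backwards by random walks, each of which enters $C$ with probability at least $1/2$ per step. Their mean length is therefore at most $5$, and Cauchy--Schwarz gives $\norm{x'_C}^2_{U_S}\le5\norm{x'}^2_{U'}$.

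Solve the reduced system, whose solution is $x'_C$, with error $e_C$. Back substitution yields $x'+e$, where $L'e$ vanishes outside $C$. Thus $\norm e_{U'}^2=e^\top L'e=e_C^\top Se_C$, whose expectation is at most $5\epsilon^2\norm{x'}_{U'}^2$. We return $\Pi(x'+e)$. Its error in the $U$-norm is at most $\sqrt3(\norm{x'-Px}_{U'}+\norm e_{U'})$. By \eqref{eq:cover} it suffices to take $\ell=O(\delta^{-2})$.
\end{proof}

\subsection{Relating the two error norms}

\begin{proposition}\label{p:filter}
Let $0<\delta<1$. Suppose that the left side of \eqref{eq:H} is at most $\delta^4\norm y^2_{U_1}$ for all $y$. Given $b=L_1x$, draw $H$, obtain $z$ from a $\delta^2$-solver for $H$, and apply a $\delta^2$-solver to $(U_H+\delta^2U_1)\hat x=U_Hz$. This is a $10\delta$-solver for $L_1$.
\end{proposition}

\begin{proof}
Let $\norm x_{U_1}=1$ and write $[\![Y]\!]=(\E Y^2)^{1/2}$. Put $x_H=H^\dagger b$ and $\sigma=\norm{(H-L_1)x}_{U_H^\dagger}$. The identities
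\[\norm{x_H-x}_{U_H}^2=(x_H-x)^\top(L_1-H)x,\qquad\norm x_{U_H}^2=1+x^\top(H-L_1)x\]
give $\norm{x_H-x}_{U_H}\le\sigma$ and $\norm x_{U_H}\le1+\sigma$. We have $[\![\sigma]\!]\le\delta^2$, and $U_H-U_1$ is the average of $H-L_1$ and its transpose. Therefore
\[
[\![\,\norm{z-x}_{U_H}]\!]\le4\delta^2,\qquad[\![\,\norm z_{U_H}]\!]\le6,\qquad[\![\,\norm{U_1x}_{U_H^\dagger}]\!]\le3 .
\]
Let $A=U_H+\delta^2U_1$ and $\Phi=A^\dagger U_H$. On $\one^\perp$ choose a $U_1$-orthonormal basis that diagonalizes $U_H$. For each diagonal entry $s>0$,
\[\frac s{s+\delta^2}\le\frac{\sqrt s}{2\delta},\qquad\frac{\delta^2}{s+\delta^2}\le\frac\delta{2\sqrt s}.\]
Hence $\norm{\Phi(z-x)}_{U_1}\le\norm{z-x}_{U_H}/(2\delta)$ and $\norm{\Phi x-x}_{U_1}\le\frac\delta2\norm{U_1x}_{U_H^\dagger}$. Finally, $\norm{\hat x-\Phi z}_{U_1}\le\delta^{-1}\norm{\hat x-\Phi z}_A$ and $\norm{\Phi z}_A\le\norm z_{U_H}$. The three errors add up to at most $2\delta+\frac32\delta+6\delta$.
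\end{proof}

\section{Random Hubs}\label{sec:hubs}

In this section graphs are undirected unweighted multigraphs with at most $N^2$ edges, and $\En(y)=\sum_e(\Delta_ey)^2$. A {\em grouping} is a family of disjoint edge sets, called groups, each with a vertex called its {\em hub}. A group and its hub lie in one connected component. We write $c(\gamma)$ for the hub of the group $\gamma$, and $c(e)$ for the hub of the group containing $e$. A {\em member} is a pair $(v,\gamma)$ such that $v$ meets an edge of $\gamma$. We want few members, and we want $y_v$ to be close to $y_{c(\gamma)}$ on average.

\subsection{Hubs from expanders}

\begin{lemma}\label{l:exp}
For a graph with $\mu$ edges, in expected time $\mu(\log4\mu)^{O(1)}$ one can partition the non-isolated vertices into connected parts and choose a hub in each part, so that at most $\mu/100$ edges are cut and, for every $y$,
\[\E\sum_v\deg(v)(y_v-y_{c(v)})^2\le(\log4\mu)^{O(1)}\En(y).\]
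Here $c(v)$ is the hub of the part containing $v$.
\end{lemma}

\begin{proof}
For bounded $\mu$ use the connected components. Otherwise subdivide each edge twice to get a simple graph, and extend $y$ linearly. Apply Fact~\ref{f:SW} with $\phi$ a small multiple of $\log^{-3}\mu$ and failure probability at most $\mu^{-2}$. Restrict the parts to the original vertices and split them into connected parts. Draw each hub with probability proportional to degree.

The expectation over a hub is twice the degree-weighted sum of squared deviations from the mean of its part. On success, Cheeger's inequality bounds the total by $O(\phi^{-2})\En(y)$. On failure, connectivity bounds it by $2\mu^2\En(y)$. We repeat if too many edges are cut, which at most doubles the expectation.
\end{proof}

\subsection{Removing the logarithms from the running time}

\begin{lemma}\label{l:hub}
There is $\Lambda=\log^{O(1)}N$, with $\Lambda\ge\log N$, for which the following holds. Given a graph with at most $\nu$ vertices and $\mu\le\nu\log N$ edges, in expected time $O(q(\mu+\nu))$ one can group all the edges, with $O(q\nu)$ members, so that for every $y$,
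\[\E\sum_e\sum_{v\in e}(y_v-y_{c(e)})^2\le\Lambda\,\En(y).\]
\end{lemma}

\begin{proof}
We describe a round that groups half of the edges with $O(\nu)$ members. After $q$ rounds at most $\nu$ edges remain. Each of these becomes its own group, with an endpoint as hub.

Let $Z=\log^cN$ for a large absolute constant $c$. A component with fewer than $Z$ edges becomes one group with any hub. It contributes at most $2Z^2$ times its energy. Suppose the other components have $\mu'\ge Z$ edges in total. Take a spanning forest of them. Give load $1/Z$ to each forest edge and to each end of each edge of the graph, and apply Lemma~\ref{l:tree}. This gives at most $4\mu'/Z$ pieces, each with at most $3Z$ forest edges and ends. Choose a representative vertex in each piece. The sum, over all ends, of the squared difference between $y$ at the end and at its representative is at most $9Z^2\En(y)$.

The {\em core} has one vertex for each piece, and each edge joins the pieces holding its ends. With $y$ evaluated at the representatives, the core has energy $O(Z^2)\En(y)$. Sample its edges independently with probability $Z^{-1/2}$ and apply Lemma~\ref{l:exp} to the sample. For large $c$ this takes expected time $O(\mu')$. A piece that is isolated in the sample is a part by itself. The edges with both ends in one part form a group, whose hub is the representative of the hub piece.

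A non-isolated piece has at most $3Z$ ends and sample degree at least one. So the expected sum in the statement is at most $Z^3\log^{O(1)}N\cdot\En(y)$. The number of members is at most the number of forest edges plus the number of pieces, which is $O(\nu)$.

It remains to count the grouped edges. Fix a partition of the core that cuts more than $\mu'/2$ edges. By Chernoff's bound, it cuts at most $\mu'/(4\sqrt Z)$ sampled edges with probability at most $\exp(-\mu'/(16\sqrt Z))$. There are $\exp(O(\mu'\log N/Z))$ partitions, so with probability at least $3/4$ this happens for none of them. With probability at least $3/4$ the sample has at most $4\mu'/\sqrt Z$ edges. If both events occur, our partition cuts at most $\mu'/2$ core edges. We repeat until it does, which at most doubles all expectations.
\end{proof}

\subsection{Hubs at small resistance}

\begin{lemma}\label{l:res}
Consider a graph with at most $\nu$ vertices, $\mu$ edges and degrees at most $\log N$. In expected time $(\mu+\nu)q^{O(1)}$ one can compute a grouping and a weighted undirected graph $X$, each of whose edges stays within a component, such that:
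\begin{enumerate}
\item[(a)] the numbers of ungrouped edges, of members and of edges of $X$ are at most $\nu q^{O(1)}$;
\item[(b)] $\E\norm y_X^2\le3\En(y)$ for every $y$;
\item[(c)] $R_X(v,c(\gamma))=O(q^{-12})$ for every member $(v,\gamma)$;
\item[(d)] $\norm y_X^2\ge\Lambda^{-1}\sum_{(v,\gamma)}(y_v-y_{c(\gamma)})^2$ for every $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:hub}. For each member, put in $X$ an edge of weight $1/\Lambda$ to its hub. These stars have expected energy at most $\En(y)$. Now work in the disjoint union of the groups, which has $\nu'=O(q\nu)$ vertices. Let $t=q^{13}$ and $Q=\lceil\Lambda t\rceil$. We perform $t$ rounds, each on the edges left by the earlier ones.

{\em One round.} Unmark all vertices. While some vertex is unmarked, grow breadth-first balls $B_0\subseteq B_1\subseteq\cdots$ around it among the unmarked vertices, until one of the following occurs.
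\begin{itemize}
\item The search has found $Q$ vertices. Mark them and call their search tree a {\em seed}. Its depth is at most $\log Q+1$.
\item A completed ball satisfies $|B_{j+1}|\le2|B_j|$. Mark $B_j$. Remove the edges with one end in $B_j$ and the other in $B_{j+1}$, and call them a {\em fragment}.
\end{itemize}
At the end, consider a remaining edge at a vertex outside the seeds. Its other end was marked earlier and lies in a seed, since otherwise the edge would be in a fragment. Attach each such vertex to a seed by one edge. The seeds and attachments form a forest. Move its edges to $X$, with weight one, and leave them ungrouped. A round takes linear time, and its fragments have at most $2\nu'$ vertices in total. The $t$ forests are edge-disjoint, so their total energy is at most $\En(y)$.

{\em Surviving edges.} Edges that survive all rounds keep their groups. An end $v$ of such an edge lies in a tree of each of the $t$ forests. In each tree, send a unit of flow from $v$ evenly to the $Q$ seed vertices, and from there along the star to the hub. By convexity the cost is $O(\log Q)$ in the tree, and it is at most $\Lambda/Q$ in the star. The forests are edge-disjoint, so the average of the $t$ flows costs $O(\log Q)/t+\Lambda/Q=O(q^{-12})$.

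{\em Fragments.} A fragment has at most $Q\log N=2^{O(q)}$ edges. Apply Lemma~\ref{l:exp} to it, make the edges inside each part a new group, and repeat on the cut edges. After $O(q)$ repetitions all its edges are grouped. Altogether there are $O(qt\nu')$ new members. Let $\deg_\gamma(v)$ be the degree of $v$ in $\gamma$. For some $\Lambda'=q^{O(1)}$, the new members satisfy
\[\E\sum_{(v,\gamma)}\deg_\gamma(v)(y_v-y_{c(\gamma)})^2\le\Lambda'\En(y).\]
For each of them, put in $X$ an edge of weight $\deg_\gamma(v)/\Lambda'$ to its hub. This completes (b). Finally, in a single pass, ungroup the edges at new members with $\deg_\gamma(v)<t\Lambda'$. There are $\nu q^{O(1)}$ such edges. Every remaining new member is joined to its hub by weight at least $t$. This gives (a), (c) and (d).
\end{proof}

\section{Application: Diagonally Dominant Systems}\label{sec:app}

\begin{corollary}
Let $M$ be a real square matrix with $m$ nonzero entries and a connected graph. Suppose that $M_{ii}\ge\sum_{j\ne i}|M_{ij}|$ and $M_{ii}\ge\sum_{j\ne i}|M_{ji}|$ for all $i$, and that the nonzero entries and the nonzero slacks in these inequalities have magnitude $m^{\pm O(1)}$. Given $b=Mx$, in the time stated in Theorem~\ref{thm:main} one can find $\hat x$ with
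\[\E\,(\hat x-x)^\top M(\hat x-x)\le\epsilon^2x^\top Mx.\]
\end{corollary}

\begin{proof}
We use Gremban's doubling \cite{Gremban}. Let $M_+$ hold the positive off-diagonal entries of $M$, and let $M_-=M-M_+$. Border $\left(\begin{smallmatrix}M_-&-M_+\\-M_+&M_-\end{smallmatrix}\right)$ by one row and one column so that all row and column sums vanish. This gives an Eulerian Laplacian $L$ with $L(x,-x,0)=(b,-b,0)$. It has at most two nontrivial components, and we solve on each. Swapping the two halves is an automorphism of $L$. Hence the map $(z_1,z_2,z_0)\mapsto\frac12(z_1-z_2,z_2-z_1,0)$ does not increase the $U$-norm, and it fixes $(x,-x,0)$. Since $\norm{(e,-e,0)}_U^2=2e^\top Me$, we may return $\frac12(z_1-z_2)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sparse}}\label{sec:proof1}

In Section~\ref{s:classes} we construct $L_1$. In Section~\ref{s:proj} we compute random near-circulations by dual ascent, and in Section~\ref{s:step} we use them to reweight the graph. Section~\ref{s:die} shows that most weights become negligible, and Section~\ref{s:assemble} assembles $H$.

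\subsection{Few weight classes per vertex}\label{s:classes}

An arc has {\em class} $i$ if $2^i\le w_e<2^{i+1}$. There are $O(\log N)$ classes, so the class of an arc is found with $O(q)$ comparisons.

\begin{lemma}\label{l:classes}
In time $O(q(m+n))$ one can compute an Eulerian Laplacian $L_1$ satisfying \eqref{eq:L1}, consisting of at most $2n$ {\em fixed} arcs and at most $m$ {\em free} arcs. There are only $O(nq)$ pairs $(v,i)$ such that $v$ meets a free arc of class $i$.
\end{lemma}

\begin{proof}
Let $T$ be a maximum-weight spanning tree, ignoring directions, and give each of its edges $f$ the length $1/w_f$. Put $Z=\log^2N$. Let $T_i$ be the union of the tree paths between the ends of the arcs of class $i$. All edges of $T_i$ have weight at least $2^i$. Suppress the vertices of degree two in $T_i$ that are not such ends, adding up lengths.

Give each end of a class-$i$ arc the load $1/Z$. Give each edge of $T_i$ of length $s$ the load $\min(1,Z^22^is)$. Delete the edges of load one, apply Lemma~\ref{l:tree} to the remaining trees, and choose a representative in each piece. Reroute each class-$i$ arc $u\to v$ as follows: along the tree from $u$ to its representative $\bar u$, then by a special arc $\bar u\to\bar v$, then along the tree to $v$. The special arcs that are not loops are the free arcs. The arcs along $T$ merge into at most $2n$ fixed arcs.

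A piece has at most $3Z$ ends and total length at most $3/(Z^22^i)$. The squared variation of $x$ along a path is at most its length times its energy. So, in the notation of Lemma~\ref{l:reroute}, each class contributes at most $36\En(x)/Z$ to $\sum_ew_eV_e(x)^2$. The total is $O(1/\log N)\En(x)$, and Lemma~\ref{l:reroute} with Cauchy--Schwarz gives \eqref{eq:L1}.

A component of $T_i$ of load less than one is a single piece, and its special arcs are loops. In any other component the number of pieces is at most a constant times its load. The total load over all classes is at most
\[\frac{2m}Z+\sum_{f\in T}\ \sum_{i:\,2^i\le w_f}\min\Big(1,\frac{Z^22^i}{w_f}\Big)=O(n\log Z)=O(nq).\]

The tree $T$ takes time $O(qm)$ \cite{Yao}. After suppression, $T_i$ has size proportional to the number of class-$i$ arcs. All these forests are built in linear total time by radix sorting the ends by class and preorder number, and taking lowest common ancestors of consecutive ends \cite{HT}. Subtree sums identify the edges that lie on the paths, and give the weights of the fixed arcs.
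\end{proof}

\subsection{A projection lemma}\label{s:proj}

\begin{lemma}\label{l:proj}
Consider a directed graph with $\mu$ arcs, $\nu'$ vertices, and between $1$ and $\log N$ arcs at each vertex. Let $(Bz)_e=\Delta_ez$. In expected time $(\mu+\sqrt N)q^{O(1)}$ one can generate a random $\hat\xi\in[-q/2,q/2]^\mu$, distributed as $-\hat\xi$ and coupled with a vector $\xi$, such that for all $e$ and $v$,
\[
\E\,\xi\xi^\top\preceq I,\qquad\E(\hat\xi_e-\xi_e)^2\le\Lambda^{-5},\qquad\E(B^\top\hat\xi)_v^2\le3\Lambda^{-3},\qquad\E\norm{\hat\xi}^2\ge\mu/4-\nu'.
\]
\end{lemma}

\begin{proof}
Let $g$ be a vector of independent uniform signs and let $\lambda=\Lambda^{-3}$. Let $(\xi,s)$ be the Euclidean projection of $(g,0)$ onto the solution space of $B^\top\xi+\sqrt\lambda\,s=0$. The dual problem is to maximize
\[D(z)=g^\top Bz-\tfrac12z^\top Az,\qquad A=B^\top B+\lambda I,\]
and the associated primal point is $x(z)=(g-Bz,-\sqrt\lambda z)$. Both sides of \eqref{eq:GR} equal $\frac12\norm{z-z^*}_A^2$. Also $\norm{z^*}_A^2\le\norm g^2=\mu$.

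We have $\xi=(I+BB^\top/\lambda)^{-1}g$. Hence $\E\,\xi\xi^\top\preceq I$ and $\E\norm\xi^2\ge\dim\ker B^\top\ge\mu-\nu'$. The covariance of $B^\top\xi$ has eigenvalues of the form $a/(1+a/\lambda)^2\le\lambda/4$. By Hoeffding's inequality, $\mathbf P(|\xi_e|>u)\le2e^{-u^2/2}$.

The matrix $A$ is an undirected Laplacian with one extra vertex grounded. Fact~\ref{f:JS} with accuracy $\Lambda^{-7}$ gives $z$ with $\E[D(z^*)-D(z)]\le\Lambda^{-14}\mu$. Now, while some coordinate of $\nabla D(z)$ exceeds $\Lambda^{-6}$ in absolute value, maximize $D$ exactly along that coordinate. Each step increases $D$ by at least $\Lambda^{-12}/(4\log N)$. It costs $O(\log N)$ if we keep the gradient and a queue of such coordinates. So the expected work is $O(\mu\Lambda^{-2}\log^2N)=O(\mu)$.

Every row of $A$ is diagonally dominant with slack $\lambda$. At termination, therefore, $\norm{z-z^*}_\infty\le\Lambda^{-6}/\lambda=\Lambda^{-3}$. Let $\hat\xi$ be $g-Bz$ with its entries clipped to $[-q/2,q/2]$. Then
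\[|\hat\xi_e-\xi_e|\le2\Lambda^{-3}+\max(0,|\xi_e|-q/2).\]
Since $\Lambda=2^{O(q)}$, the tail bound gives the second claim. The third follows from $\E(B^\top\hat\xi)_v^2\le\lambda/2+2\Lambda^{-5}\log^2N$. The fourth follows from $\hat\xi_e^2\ge\xi_e^2/2-(\hat\xi_e-\xi_e)^2$. Finally, multiply $\xi$ and $\hat\xi$ by one independent uniform sign.
\end{proof}

The coordinate steps cannot be skipped. Fact~\ref{f:JS} controls only the total error, which might be concentrated where the vector $y$ in \eqref{eq:H} has its energy.

\subsection{One reweighting step}\label{s:step}

Let $w^0$ be the weights of the free arcs of $L_1$, and let $\beta=\Lambda^{-2}$. A free arc is {\em alive} while $w_e\ge\beta w_e^0$. After that it is {\em dead} and keeps its weight. We perform $r=q^5$ steps, each of which multiplies every alive weight by a factor in $[\frac12,\frac32]$. Let $\En_k$ be the energy of the alive arcs before step $k$.

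Step $k$ starts by forming the {\em class graph} of the alive arcs. Each class gets its own copy of the vertices it meets, and copies are split further until all degrees are at most $\log N$. The class of an arc has changed by at most $r$. By Lemma~\ref{l:classes}, the class graph has $O(nqr+m/\log N)=O(nq^6)$ vertices.

Apply Lemma~\ref{l:res} to the class graph. Write $\omega_e=\omega_\gamma=2^i$ for arcs and groups of class $i$. Multiply the edges of $X$ in class $i$ by $2^i$, identify the copies of each vertex, and call the result $X_k$. Use (b) and (d) with the vector equal to $2^{i/2}y$ on class $i$, and note that identifying vertices cannot increase resistance. Conditionally on the earlier steps,
\begin{equation}\label{eq:Xk}
\E\norm y_{X_k}^2\le3\En_k(y),\qquad R_{X_k}(v,c(\gamma))=\frac{O(q^{-12})}{\omega_\gamma},\qquad\norm y_{X_k}^2\ge\sum_{(v,\gamma)}\frac{\omega_\gamma}\Lambda(y_v-y_{c(\gamma)})^2 .
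\end{equation}

Apply Lemma~\ref{l:proj} to the disjoint union of the groups, whose vertices are the members. For each grouped arc set
\[\boxed{\quad w_e\gets w_e+\omega_e\hat\xi_e/q\quad}\]
The member $(v,\gamma)$ acquires the excess inflow $a_{v,\gamma}=\omega_\gamma(B^\top\hat\xi)_{v,\gamma}/q$. Add a fixed {\em patch arc} of weight $|a_{v,\gamma}|$, from $v$ to $c(\gamma)$ if the excess is positive and in the other direction if it is negative. The excesses of a group sum to zero. So the total change in each group is a circulation, and the graph stays Eulerian. Let $E_k$ be the change of its Laplacian.

By the symmetry of $\hat\xi$, each free weight is a martingale. In particular $\E\,\En_k(y)\le2\norm y_{U_1}^2$.

\begin{lemma}\label{l:step}
For every $y$, both $\E\norm{E_ky}^2_{X_k^\dagger}$ and $\E\norm{E_k^\top y}^2_{X_k^\dagger}$ are $O(q^{-12})\norm y^2_{U_1}$.
\end{lemma}

\begin{proof}
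A circulation $f$ satisfies $\sum_ef_e\Delta_ey=0$. So, within each group, we may replace $x_v$ by $x_v-x_{c(\gamma)}$ in \eqref{eq:L}. Let $h(e)$ be the head of $e$. This gives $E_ky=r_1+r_2+r_3$, where
\[
r_1=\frac1q\sum_e\omega_e\xi_e\,\Delta_ey\,(\one_{h(e)}-\one_{c(e)}),
\]
$r_2$ is the same sum with $\hat\xi-\xi$ in place of $\xi$, and $r_3$ comes from the patch arcs. Condition on the earlier steps, on the groups and on $X_k$. Since $\E\,\xi\xi^\top\preceq I$,
\[\E\norm{r_1}^2_{X_k^\dagger}\le\sum_e\omega_e^2(\Delta_ey)^2R_{X_k}(h(e),c(e))=O(q^{-12})\En_k(y).\]
Both $r_2$ and $r_3$ have the form $\sum\rho_{v,\gamma}(\one_v-\one_{c(\gamma)})$. By \eqref{eq:sub} and the last part of \eqref{eq:Xk}, the squared norm of such a vector is at most $\Lambda\sum\rho_{v,\gamma}^2/\omega_\gamma$. In $r_2$ each coefficient is a sum of at most $\log N$ terms. In $r_3$ it is at most $|a_{v,\gamma}|\,|y_v-y_{c(\gamma)}|$ in absolute value. Lemma~\ref{l:proj} therefore gives
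\[\E\norm{r_2}^2_{X_k^\dagger}\le\Lambda^{-3}\En_k(y),\qquad\E\norm{r_3}^2_{X_k^\dagger}\le3\Lambda^{-1}\norm y_{X_k}^2 .\]
Take full expectations and use $\Lambda\ge q^{12}$. For the transpose, a circulation satisfies
\[\sum_{e=(u\to v)}f_e\,y_v\,\Delta_ex=-\sum_{e=(u\to v)}f_e\,x_u\,\Delta_ey,\]
so the same argument applies with tails in place of heads.
\end{proof}

\subsection{Most arcs die}\label{s:die}

\begin{lemma}\label{l:die}
The expected number of arcs alive after $r$ steps is $nq^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\rho_e=w_e/w_e^0$ and $p=1/\ln(1/\beta)=\Theta(1/q)$. Before step $k$, let $A_k$ be the number of alive arcs and let $\Psi_k$ be the sum of $\rho_e^p$ over them. Alive arcs have $\rho_e^p\ge1/3$. Every $\rho>0$ satisfies $\rho^p\le3+3\beta\rho$, as one sees by comparing $\rho$ with $1/\beta$. Since $\E\rho_e=1$ and $\beta m\le n$,
\begin{equation}\label{eq:psi}
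\tfrac13\E A_k\le\E\Psi_k\le3\E A_k+3n .
\end{equation}
A step multiplies $\rho_e$ by $1+u_e$, where $u_e$ is symmetric and $|\hat\xi_e|/(2q)\le|u_e|\le1/2$. For $p\le1/2$ the binomial series gives $\frac12[(1+u)^p+(1-u)^p]\le1-pu^2/4$.

Let $n_1=nq^{O(1)}$, with $n_1\ge n$, bound both the number of ungrouped arcs and the number of members. Given the earlier steps, Lemma~\ref{l:proj} yields $\E\norm{\hat\xi}^2\ge A_k/4-2n_1$. Deaths only decrease $\Psi$. Hence, for some $\eta=\Theta(q^{-3})$,
\[\E\Psi_{k+1}\le\E\Psi_k-\eta(\E A_k-8n_1)\le(1-\eta/3)\,\E\Psi_k+9\eta n_1 .\]
Therefore $\E\Psi_{r+1}\le m\exp(-\Omega(q^2))+27n_1=O(n_1)$. Now use \eqref{eq:psi}.
\end{proof}

\subsection{Assembling the sparse graph}\label{s:assemble}

Apply Lemma~\ref{l:hub} to the class graph of the initial weights $w^0$. Reroute each dead arc $e=(u\to v)$ along $u\to c(e)\to v$, and let $E_0$ be the change of the Laplacian. Let $X_0$ be the undirected graph with edges $\{u,c(e)\}$ and $\{v,c(e)\}$ of weight $w_e$ for each dead arc. From \eqref{eq:L},
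\[x^\top E_0y=\sum_{e\text{ dead}}w_e(x_{c(e)}-x_v)(y_{c(e)}-y_u).\]
So $\norm{E_0y}_{X_0^\dagger}$ and $\norm{E_0^\top y}_{X_0^\dagger}$ are at most $\norm y_{X_0}$. Dead arcs have $w_e<\beta w_e^0$, hence $\E\norm y_{X_0}^2=O(\beta\Lambda)\norm y^2_{U_1}$.

Let $T$ now be a maximum-weight spanning tree of $L_1$, and let $\tau$ be its least weight. Let $W$ have an undirected edge of weight $\tau/N^5$ on every pair of vertices that is joined in the current graph, in $T$ or in some $X_k$. There are at most $N^2$ pairs, so $W\preceq N^{-2}T$. Define
\[
H\eqdef L_1+\sum_{k=0}^rE_k+Y,\qquad Y\eqdef X_0+q^{-6}\sum_{k=1}^rX_k+q^{-1}T+W .
\]
This is a connected Eulerian Laplacian with $U_H\succeq Y$. By \eqref{eq:Xk},
\[\E\norm y_Y^2=O(\Lambda^{-1}+rq^{-6}+q^{-1})\norm y_{U_1}^2=O(q^{-1})\norm y^2_{U_1}.\]
By \eqref{eq:sub} and Lemma~\ref{l:step},
\[
\E\Big\lVert\sum_{k=0}^rE_ky\Big\rVert^2_{Y^\dagger}\le\E\norm y_{X_0}^2+q^6\sum_{k=1}^r\E\norm{E_ky}^2_{X_k^\dagger}=O(q^{-1})\norm y_{U_1}^2,
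\]
and likewise for the transposes. Since $\norm{Yy}_{Y^\dagger}=\norm y_Y$, we obtain \eqref{eq:H}.

After merging parallel arcs, the fixed arcs, the patch arcs, the rerouted dead arcs, $T$ and all the $X_k$ contribute $nq^{O(1)}$ arcs. If the number of alive arcs exceeds twice the bound of Lemma~\ref{l:die}, we start again. This at most doubles the expected time and the left side of \eqref{eq:H}. Adding $W$ at most doubles the number of arcs. None of these exponents depends on the exponent in the weight bound, so $c_0$ is absolute. Each of the $r$ steps takes expected time $(m+n)q^{O(1)}$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof2}

We check in turn the accuracy of Algorithm~\ref{alg:main}, its running time, and the range of the weights it produces.

\subsection{Accuracy}

Suppose that the recursive calls are $\frac12$-solvers. Then the loop over $k$ is a $\delta^2$-solver for $H$. For large $N$, Theorem~\ref{thm:sparse} and Proposition~\ref{p:filter} give a $10\delta$-solver for $L_1$. Here we condition on the eliminations, so that the right-hand side is fixed before $H$ is drawn. By \eqref{eq:L1} and Lemma~\ref{l:perturb}, this is a $41\delta$-solver for the last eliminated system.

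There are at most $R=\lceil64\ln K\rceil$ eliminations. By Proposition~\ref{p:elim}, the final accuracy is at most $C_1^R(41+R)\delta$. Choose $\delta$ to make this $\frac12$. Then $\log(1/\delta)=O(\log K)$, with an absolute constant. We fix $K\ge4$ so large that the number of recursive calls is at most $\sqrt K$. By induction, Algorithm~\ref{alg:main} is a $\frac12$-solver.

\subsection{Running time}

A call with parameter $n$ starts with at most $nq^{c_0}$ arcs. An elimination is performed only when there are more than $n/K$ vertices. As $R$ and $\delta$ are constants, all graphs in the call have $nq^{O(1)}\le(n/K)\log N$ arcs. So Theorem~\ref{thm:sparse} applies, and $H$ is a valid input with parameter $n/K$. Apart from its recursive calls, the call takes expected time $nq^{O(1)}$.

At depth $j$ there are at most $K^{j/2}$ calls, each with $n=N/K^j$. The depths $j<J$ therefore cost $Nq^{O(1)}$ in total. Depth $J$ costs $K^{-J/2}N\log^{O(1)}N$, which is $O(N)$ for a suitable $J=O(q)$. All parameters satisfy $n\ge N/\log^{O(1)}N\ge\sqrt N$, so the padding is free.

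\subsection{Range of the weights}

Call the least weight in a maximum-weight spanning tree the {\em bottleneck}. We claim that an elimination reduces it by a factor of at most $4\ell d^2=q^{O(1)}$. For $f\in F$, let $f^-\to f$ and $f\to f^+$ be the heaviest arcs from and to $C$. Each carries at least a $1/(2d)$ share of the weighted out-degree of $f$. For $v\in C$ put $v^-=v^+=v$. An arc $u\to v$ of weight $w$ then yields a walk from $u^-$ to $v^+$ of weight at least $w/(4\ell d^2)$. For each end $f\in F$ of this arc there is also such a walk from $f^-$ to $f^+$. The claim follows.

Rerouting in Lemma~\ref{l:classes} does not reduce the bottleneck, and $H$ contains $T/q$. So over $J=O(q)$ levels the bottleneck shrinks by a factor of at most $N^{o(1)}$. Because of $W$, every weight of $H$ is at least $N^{-5}$ times the bottleneck of $L_1$.

An elimination, and the passage to $L_1$, each multiply the total weight by $O(1)$. The $r$ reweighting steps and all added graphs multiply it by $2^{O(r)}$. Over $J$ levels this is again $N^{o(1)}$. Hence the inputs of all calls have weights $N^{\pm O(1)}$, with one exponent for all depths. Within a call, each eliminated graph has weights that are sums of products and quotients of boundedly many earlier weights and degrees, so they too are $N^{\pm O(1)}$. The weights of $L_1$ are sums of these.

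Finally, $\lceil\log(1/\epsilon)\rceil$ applications of Algorithm~\ref{alg:main} to the residual give an $\epsilon$-solver. \qed

\section{Conclusion}\label{sec:conc}

Eulerian Laplacian systems can be solved with $(\log\log m)^{O(1)}$ expected operations per arc and per bit of accuracy. The same holds for matrices that are diagonally dominant by rows and by columns. The sparsification step is analyzed by second moments on one vector, and its numerical work consists of undirected solves and dual coordinate ascent.

We have not removed the $\log\log m$ factors or analyzed rounding errors. We have also not treated general directed Laplacians, for which the reduction of \cite{CKPPSV} to the Eulerian case has logarithmic costs of its own.

{\small
\begin{thebibliography}{99}
\bibitem{CGPSSW} T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani and J.~Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. FOCS, 2018.
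\bibitem{CKKPPRS} M.~B. Cohen, J.~Kelner, R.~Kyng, J.~Peebles, R.~Peng, A.~B. Rao and A.~Sidford. Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. FOCS, 2018.
\bibitem{CKPPRSV} M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~B. Rao, A.~Sidford and A.~Vladu. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. STOC, 2017.
\bibitem{CKPPSV} M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~Sidford and A.~Vladu. Faster algorithms for computing the stationary distribution, simulating random walks, and more. FOCS, 2016.
\bibitem{CKPPR} M.~B. Cohen, R.~Kyng, J.~W. Pachocki, R.~Peng and A.~Rao. Preconditioning in expectation. arXiv:1401.6236, 2014.
\bibitem{GR} R.~M. Gower and P.~Richt\'arik. Stochastic dual ascent for solving linear systems. arXiv:1512.06890, 2015.
\bibitem{Gremban} K.~Gremban. {\em Combinatorial preconditioners for sparse, symmetric, diagonally dominant linear systems}. PhD thesis, Carnegie Mellon University, 1996.
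\bibitem{HT} D.~Harel and R.~E. Tarjan. Fast algorithms for finding nearest common ancestors. {\em SIAM J. Comput.} 13, 1984.
\bibitem{JSSTZ} A.~Jambulapati, S.~Sachdeva, A.~Sidford, K.~Tian and Y.~Zhao. Eulerian graph sparsification by effective resistance decomposition. SODA, 2025.
\bibitem{JS} A.~Jambulapati and A.~Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. {\em ACM Trans. Algorithms}, 2025. arXiv:2011.08806.
\bibitem{KOSZ} J.~Kelner, L.~Orecchia, A.~Sidford and Z.~A. Zhu. A simple, combinatorial algorithm for solving SDD systems in nearly-linear time. STOC, 2013.
\bibitem{KX} I.~Koutis and S.~C. Xu. Simple parallel and distributed algorithms for spectral graph sparsification. {\em ACM Trans. Parallel Comput.} 3, 2016.
\bibitem{KLPSS} R.~Kyng, Y.~T. Lee, R.~Peng, S.~Sachdeva and D.~A. Spielman. Sparsified Cholesky and multigrid solvers for connection Laplacians. STOC, 2016.
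\bibitem{KMP} R.~Kyng, S.~Meierhans and M.~Probst Gutenberg. Derandomizing directed random walks in almost-linear time. FOCS, 2022.
\bibitem{LM} S.~Lovett and R.~Meka. Constructive discrepancy minimization by walking on the edges. {\em SIAM J. Comput.} 44, 2015.
\bibitem{PS} R.~Peng and Z.~Song. Sparsified block elimination for directed Laplacians. STOC, 2022.
\bibitem{SW} T.~Saranurak and D.~Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA, 2019.
\bibitem{ST} D.~A. Spielman and S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC, 2004.
\bibitem{Yao} A.~C. Yao. An $O(|E|\log\log|V|)$ algorithm for finding minimum spanning trees. {\em Inform. Process. Lett.} 4, 1975.
\end{thebibliography}}

\section{Appendix: Three Elementary Lemmas}

The first lemma bounds the effect of rerouting an arc. It also applies when the weight of an arc is divided among several walks.

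\begin{lemma}[Rerouting]\label{l:reroute}
Replace an arc $e=(u\to v)$ of weight $w$ by a walk from $u$ to $v$ whose arcs all have weight $w$. This preserves the Eulerian property. Call one arc of the walk special, and let $V_e(x)$ be the sum of $|\Delta x|$ over its other arcs. Then $x^\top Ly$ changes by at most
\[w\big(|\Delta_ex|\,V_e(y)+V_e(x)\,|\Delta_ey|+2V_e(x)V_e(y)\big).\]
\end{lemma}

\begin{proof}
The difference between in-weight and out-weight is unchanged at every vertex. If the walk is $a_0,\dots,a_k$, the change of $x^\top Ly$ equals $w\sum_{i\ge1}(x_{a_i}-x_v)(y_{a_i}-y_{a_{i-1}})$. For the special arc, the two factors are at most $V_e(x)$ and $|\Delta_ey|+V_e(y)$ in absolute value. For the other arcs, the first factor is at most $|\Delta_ex|+V_e(x)$, and the absolute values of the second factors sum to $V_e(y)$.
\end{proof}

The second lemma is a standard property of the notion of approximation introduced in \cite{CKPPRSV}.

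\begin{lemma}[Perturbation]\label{l:perturb}
Let $L,L'$ be connected Eulerian Laplacians with $|x^\top(L'-L)y|\le\alpha\norm x_U\norm y_U$ for all $x,y$, where $\alpha\le1/2$. Then an $\epsilon$-solver for $L'$ is a $(4\epsilon+2\alpha)$-solver for $L$.
\end{lemma}

\begin{proof}
Taking $x=y$ gives $\frac12U\preceq U'\preceq\frac32U$. If $L'x'=Lx$, then $\norm{x'-x}_{U'}^2=(x'-x)^\top(L-L')x$, so $\norm{x'-x}_U\le2\alpha\norm x_U$. The root mean square distance of the output from $x'$, in the $U$-norm, is at most $\sqrt3\,\epsilon\norm{x'}_U\le4\epsilon\norm x_U$.
\end{proof}

The third is a version of the tree decomposition of \cite{ST}.

\begin{lemma}[Tree partition]\label{l:tree}
Suppose that the edges of a tree, and some tokens placed on its vertices, carry loads in $[0,1]$ with total $s$. In linear time one can partition the edges and tokens into at most $1+s$ pieces, each of load at most $3$. The edges of a piece form a subtree, possibly a single vertex, that contains its tokens.
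\end{lemma}

\begin{proof}
Treat tokens as pendant edges and work upwards from the leaves. Each child passes up an open piece of load less than $1$, which has load less than $2$ once the edge to the parent is added. At the parent, merge these pieces one at a time, and close the current piece as soon as its load reaches $1$. Pass up what remains. Closed pieces have load in $[1,3)$, and at most one open piece is left at the root.
\end{proof}

\end{document}
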